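\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{notat}{Notation}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\coef}{coef}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\J}{\mathcal{J}}

\title{Some cases of Serre's uniformity problem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lemos proved that Serre's uniformity problem has a positive answer for the non-CM elliptic curves over $\Q$ whose mod $q$ image lies in the normaliser of a split Cartan subgroup for some prime $q$. For odd $q$, we extend this to every number field $K=\Q(j(E))$, with an effective bound depending only on $[K:\Q]$. We then remove the hypothesis at $q$ over a family of non-abelian fields. If $F$ is a non-Galois quartic CM field, or a totally real dihedral quartic field, then $\bar\rho_{E,p}$ is surjective for all $p>C_F$ and all non-CM curves $E/F$ whose $j$-invariant lies outside the quadratic subfield.
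\end{abstract}

\maketitle

\section{Introduction}

For an elliptic curve $E$ over a number field $K$ and a prime $p$, let $\bar\rho_{E,p}:G_K\to\GL_2(\F_p)$ be the representation on $E[p]$. Its determinant is the cyclotomic character. Hence, for $p$ unramified in $K$, it is surjective as soon as its image contains $\SL_2(\F_p)$.

\begin{thm}[Serre \cite{serre}]
If $E/K$ has no complex multiplication, then $\bar\rho_{E,p}$ is surjective for all but finitely many $p$.
\end{thm}

The uniformity problem is to bound the excluded primes in terms of $K$ alone. Over $\Q$, the only proper subgroup that might still occur as an image for $p>37$ is the normaliser of a non-split Cartan subgroup \cite{mazur78,bp,bpr,fl}. Lemos excluded it for curves with a non-trivial rational cyclic isogeny \cite{lemos1}, and then proved the following.

\begin{thm}[{\cite[Theorem 1.4]{lemos2}}]\label{lemos}
Let $E/\Q$ be a non-CM elliptic curve whose mod $q$ image lies in the normaliser of a split Cartan subgroup for some prime $q$. Then $\bar\rho_{E,p}$ is surjective for all $p>37$.
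\end{thm}

Less is known over other fields. The Borel case was studied by Momose \cite{momose} and by Larson and Vaintrob \cite{lv}. Uniform surjectivity was proved for strict $\Q$-curves over an imaginary quadratic field by Le~Fourn \cite{lefourn}, following Ellenberg \cite{ellenberg}, and for certain other quadratic $\Q$-curves in \cite{lemos2}. Turcas \cite{turcas} has deduced uniformity over all number fields from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{turcas} that Alp\"oge has announced proofs of that conjecture and of uniformity, in an archive which omits the proofs. The announced result would imply our theorems. We make no use of it, and our proofs are unconditional.

Our first result extends Theorem~\ref{lemos} to all number fields.

\begin{thm}\label{splitmain}
For every $d\geq1$ there is an effectively computable constant $C_d$ with the following property. Let $E$ be a non-CM elliptic curve over $K=\Q(j(E))$, with $[K:\Q]\leq d$. Suppose that, for some prime $q$, the image of $\bar\rho_{E,q}$ lies in the normaliser of a split Cartan subgroup. If $q=2$, suppose also that no two distinct conjugates of $j(E)$ are linked by an isogeny of $2$-power degree. Then the image of $\bar\rho_{E,p}$ contains $\SL_2(\F_p)$ for every $p>C_d$.
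\end{thm}

Here the normaliser of a split Cartan subgroup means the stabiliser of a pair of lines. The two side conditions are empty when $K=\Q$. Without either of them the statement would contain the whole uniformity problem over $\Q$: given $E_0/\Q$, one could pass to $\Q(E_0[3])$, or to a quotient of $E_0$ by a point of order $2$.

Our second and main result removes the hypothesis at $q$. Call a quartic field $F$ \emph{admissible} if it is not Galois over $\Q$, contains a real quadratic field $F_0$, and is either totally real or totally imaginary. Thus every non-Galois quartic CM field is admissible.

\begin{thm}\label{quarticmain}
Let $F$ be an admissible quartic field. There is a constant $C_F$ such that $\bar\rho_{E,p}$ is surjective for every $p>C_F$ and every non-CM elliptic curve $E/F$ with $j(E)\notin F_0$.
\end{thm}

Nothing is assumed here about the reduction of $E$, its isogenies, or its images at small primes. Most of the proof also works over any extension of $F$.

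\begin{thm}\label{extension}
Let $F$ be an admissible quartic field and let $d\geq4$. There is an effectively computable constant $C_{F,d}$ with the following property. Let $E$ be a non-CM elliptic curve over $K=\Q(j(E))$, with $F\subseteq K$ and $[K:\Q]\leq d$, and let $p>C_{F,d}$. Then either the image of $\bar\rho_{E,p}$ contains $\SL_2(\F_p)$, or $E$ has a $K$-rational subgroup $C$ of order $p$ such that $j(E/C)$ is conjugate to $j(E)$.
\end{thm}

As in \cite{mazur78,merel,dm,ellenberg,lemos2}, the arithmetic input is that a non-zero central $L$-value forces a Mordell--Weil group to be finite. We exploit it through heights rather than formal immersions. The conjugates of a point on a modular curve give a divisor $D$ killed by an operator of the shape $\sum_n\lambda(n)T_n/n$, smoothly truncated. The numbers $\langle T_nx,z\rangle$ given by the N\'eron--Tate pairing are the coefficients of a cusp form, as in Gross and Zagier \cite{gz}. A sharp form of Mumford's inequality \cite{mumford} bounds them from above, and the functional equation turns this into a two-sided bound. We deduce that, when $j(E)$ has large height, the first terms of the relation cannot be cancelled by its tail. As in \cite{bp}, an isogeny estimate shows that the height is indeed large. Mumford's inequality and the winding quotient were combined earlier by Parent \cite{parent} to bound heights of quadratic points on $X_0(p)$.

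On a curve of level $N$, this argument handles relations of length $o(N)$. The relation behind Theorem~\ref{splitmain} has length $\sqrt N$. For an admissible field no Dirichlet twist is of use, since $F_0$ is its largest abelian subfield and the corresponding signs are all $-1$. We twist instead by an even two-dimensional Artin representation. The relation then has length of order $N$, and the direct bound for its tail is at least as large as the main term. We gain a power of $\log N$ with a sieve, using the fact that three quarters of the Frobenius traces of this representation vanish. The idea of sieving at such a boundary is borrowed from Holowinsky \cite{hol}.

These results fall short of the full uniformity problem. They say nothing new over $\Q$, where Theorem~\ref{lemos} has the better constant, and they leave out the case $j(E)\in F_0$. The constant $C_F$ is ineffective, because the Brauer--Siegel theorem is used to remove the second alternative of Theorem~\ref{extension}.

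\section{Modular curves and Hecke correspondences}\label{review}

\begin{notat}
We write $h$ for the absolute logarithmic Weil height, $\tau(n)$ and $\sigma(n)$ for the number and the sum of the divisors of $n$, and $r_c(n)$ for Ramanujan's sum. Implied constants are absolute until Section~\ref{quartic}. We put $\theta(t)=\sum_{k\geq1}e^{-tk^2}$ and $\theta(\infty)=0$, so that
\begin{equation}\label{theta}
\tfrac12\sqrt{\pi/t}-1\leq\theta(t)\leq\tfrac12\sqrt{\pi/t},\qquad t^{-1/2}e^{-t}\ll\theta(t)\ll t^{-1/2}e^{-t/2}.
\end{equation}
\end{notat}

Let $P$ be $1$ or an odd prime, and let $M$ be a square-free integer prime to $P$, such that $MP$ has one or two prime factors. We work on the smooth projective modular curve
\[
X=X_0(M)\times_{X(1)}X_{\rm ns}(P),\qquad\text{and put } N=MP^2 .
\]
A non-cuspidal point is a triple $(E,C,\iota)$, where $C$ is cyclic of order $M$ and $\iota$ is an endomorphism of $E[P]$ whose square is a fixed non-square of $\F_P$ (see \cite{kp}; omit $\iota$ if $P=1$). The degree $V$ of $j:X\to\mathbb P^1$ satisfies $V\asymp N$, and there are $O(\sqrt N)$ cusps. There are at most $8$ elliptic points, that is, points over $0$ or $1728$ at which $j$ is unramified. Indeed, an automorphism of order $4$ or $6$ is non-scalar modulo every prime, so it preserves at most two level structures at that prime.

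For a prime $\ell\mid M$ let $w_\ell$ be the Atkin--Lehner involution, and let $w_P$ replace $\iota$ by $-\iota$. Let $w$ be the product of all these involutions.

A \emph{morphism} $(E,C,\iota)\to(E',C',\iota')$ is an isogeny $\phi$ with $\phi(C)\subseteq C'$ and $\phi\iota=\iota'\phi$. Let $Z_nx$ be the sum of the targets of the morphisms of degree $n$ with source $x$, taken up to isomorphism. This defines an effective correspondence over $\Q$, of degree at most $4\sigma(n)$, which preserves cuspidal divisors and commutes with the involutions. We have $Z_{mn}=Z_mZ_n$ for coprime $m,n$, and $Z_n=T_n$ for $n$ prime to $N$.

A \emph{non-CM point} is a non-cuspidal point of $X(\bar\Q)$ whose elliptic curve has no complex multiplication. For such points let $\nu(x,y)$ be the least degree of a morphism $x\to y$, or $\infty$ if there is none. The function $\nu$ is symmetric, equals $1$ only on the diagonal, and satisfies $\nu(x,z)\leq\nu(x,y)\nu(y,z)$. Every morphism is a multiple of the smallest one, so
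\begin{equation}\label{coef}
\coef_y(Z_nx)=\begin{cases}1&\text{if }n=\nu(x,y)k^2\text{ for some }k\geq1,\\0&\text{otherwise,}\end{cases}
\end{equation}
where $\coef_y$ denotes the coefficient of $y$ in a divisor. Write $h(x)=h(j(x))$, with $h(x)=0$ at the cusps. By \cite[Theorem 1.1]{pazuki},
\begin{equation}\label{isog}
|h(x)-h(y)|\leq12\log n+10
\end{equation}
whenever the underlying curves are linked by an isogeny of degree $n$.

Let $J$ be the Jacobian of $X$. Equip $\J=J(\bar\Q)\otimes\R$ with the N\'eron--Tate pairing $\langle\ ,\ \rangle$ and its norm $\|\ \|$. We identify a divisor $D$ with the class of $D-(\deg D)\infty$ in $\J$. Cuspidal divisors have class zero, by the Manin--Drinfeld theorem.

When $P>1$, the theorem of Chen and de Smit--Edixhoven \cite{chen,dse} gives a $\Q$-isogeny between $J$ and $J_0(M)\times J_0(N)^{P\text{-new}}$. It comes from relations between permutation modules of $\GL_2(\F_P)$, so it is compatible with the Hecke operators, degeneracy maps and involutions away from $P$. The involution $w_P$ corresponds to $(1,w_{P^2})$. In all cases, therefore, $\J=\bigoplus_f\J_f$, where $f$ runs over newforms of weight $2$, trivial character and level $N_f\mid N$. As a Galois module, $\J_f$ is a sum of copies of the $f$-eigenspace in $A_f(\bar\Q)\otimes\R$.

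\begin{lem}\label{modular}
For $a,b\in\J$, the series $\Phi_{a,b}(\omega)=\sum_{n\geq1}\langle Z_na,b\rangle e^{2\pi in\omega}$ lies in $S_2(\Gamma_0(N))$, and its image under the Fricke involution is $\Phi_{wa,b}$. If $a\in\J_f$, then $\Phi_{a,b}$ is a linear combination of forms $f(k\omega)$. If moreover $M=1$, it equals $\langle a,b\rangle f$.
\end{lem}

\begin{proof}
We may assume that $a\in\J_f$ and that $w_\ell a=\epsilon_\ell a$ for all primes $\ell\mid N$. We claim that
\[
\sum_kZ_{\ell^k}a\,t^k=Q_\ell(t)\sum_ka_{\ell^k}(f)t^k\cdot a,
\]
where $Q_\ell=1+\epsilon_\ell\ell t$ if $\ell\mid M$ and $\ell\nmid N_f$, where $Q_\ell=1-a_\ell(f)t+\ell^2t^2$ if $\ell=P\nmid N_f$, and where $Q_\ell=1$ otherwise.

This is clear for $\ell\nmid N$. For $\ell\mid N$, let $\pi_1$ be the map which forgets the structure at $\ell$.

Suppose that $\ell\mid M$, and put $\pi_2=\pi_1w_\ell$. Separating the isogenies that kill $C[\ell]$ from the others gives $Z_{\ell^k}=U_\ell^k+\pi_1^*T_{\ell^{k-1}}\pi_{2*}$ for $k\geq1$. This proves the claim when $\ell\mid N_f$. Next, given $\phi$ and a line $C'$, the number of lines of $E[\ell]$ mapped into $C'$ is $\ell+1$ if $\phi(E[\ell])\subseteq C'$, and $1$ otherwise. Hence
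\[
Z_{\ell^k}\pi_1^*=\pi_1^*T_{\ell^k}+\ell\,\pi_2^*T_{\ell^{k-1}},
\]
and the same holds with $\pi_1,\pi_2$ exchanged. When $\ell\nmid N_f$ we have $a=\pi_1^*a_0+\epsilon_\ell\pi_2^*a_0$ for some $a_0$, and the claim follows.

Suppose that $\ell=P$. A morphism is either bijective or zero on $E[P]$. So $Z_P=0$, and $Z_{P^k}=\pi_1^*T_{P^{k-2}}\pi_{1*}$ for $k\geq2$. These operators vanish on the $P$-new part. On the old part $\epsilon_P=1$ and $Z_{P^k}$ acts by $P(P-1)a_{P^{k-2}}(f)$. This proves the claim.

Thus $\Phi_{a,b}=\langle a,b\rangle\prod_\ell Q_\ell(V_\ell)f$, where $V_\ell f(\omega)=f(\ell\omega)$. This form has Atkin--Lehner eigenvalue $\epsilon_\ell$ at each $\ell\mid N$.
\end{proof}

Let $B>0$ and let $c$ be prime to $N$. Apply the transformation law at the points $k/c+i/(2\pi B)$ and sum over the $k\bmod c$ prime to $c$. This gives
\begin{equation}\label{voronoi}
\sum_n\langle Z_na,b\rangle r_c(n)e^{-n/B}=-\frac B{B_c}\sum_n\langle Z_nwa,b\rangle r_c(n)e^{-n/B_c},\qquad B_c=\frac{Nc^2}{4\pi^2B}.
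\end{equation}

Finally, we recall the estimate which makes our heights large.

\begin{thm}[Masser--W\"ustholz \cite{mw}]\label{mw}
There are effective absolute constants $c_1,c_2$ with the following property. If $E$ is a non-CM elliptic curve over a number field of degree $d$ and $p>c_1\max\{d,h(j(E))\}^{c_2}$, then the image of $\bar\rho_{E,p}$ contains $\SL_2(\F_p)$.
\end{thm}

\section{Heights of Hecke translates}\label{heights}

\subsection{Green functions}

Let $L$ be a number field over which all the points considered are defined. For a place $v$ of $L$ put $n_v=[L_v:\Q_v]/[L:\Q]$, and let $|\ |_v$ extend the usual absolute value of $\Q_v$. At finite places we use potential theory on the Berkovich curve over $\C_v$ \cite{thuillier,zhang}.

Let $\mu_v^0$ be the Fubini--Study probability measure on $\mathbb P^1$ if $v$ is infinite, and the Dirac mass at the Gauss point if $v$ is finite. Put $\mu_v=V^{-1}j^*\mu^0_v$. Let $g_v$ be the symmetric Green function of $\mu_v$. Thus $g_v(x,\cdot)$ has the singularity $-\log|t|_v$ in a local parameter $t$ at $x$, has curvature $\mu_v$, and has mean zero for $\mu_v$.

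The divisor $x$, equipped with these Green functions, has the same curvature at every place as the metrised class $V^{-1}j^*\mathcal O(1)$. That class is cuspidal and has self-intersection $1/(2V)$. So the Faltings--Hriljac formula \cite{faltings,zhang} gives
\begin{equation}\label{hodge}
\langle x,y\rangle=\frac{h(x)+h(y)+O(1)}V-\sum_vn_vg_v(x,y)\qquad(x\neq y).
\end{equation}

\begin{lem}\label{green}
There are numbers $\epsilon_v\geq0$ with $g_v\geq-\epsilon_v$ and $\sum_vn_v\epsilon_v\ll(\log N)/N$. Consequently there is an absolute constant $C$ such that
\begin{equation}\label{mumford}
\langle x,y\rangle\leq C\,\frac{h(x)+h(y)+\log N}N\qquad(x\neq y).
\end{equation}
\end{lem}

\begin{proof}
Let $v$ be infinite. We use the heat semigroup, in the spirit of \cite{jk}. Put $m=j^*\mu_v^0$. Let $S_t$ be the semigroup on $L^2(m)$ attached to the Dirichlet form $\frac1{2\pi}\int|d\phi|^2$, and let $\Pi$ be the projection onto the constants. With respect to $m$, the kernel of $\Pi$ is $1/V$ and the kernel of $\int_0^\infty(S_t-\Pi)\,dt$ is $g_v$.

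The measure $m$ is at most an absolute constant times hyperbolic area, because $\operatorname{Im}(\omega)|j'(\omega)|/(1+|j(\omega)|^2)$ is bounded. Selberg's bound $\lambda_1\geq3/16$ \cite{selberg} therefore gives $S_t$ an absolute spectral gap $c>0$. Moreover, $S_t$ preserves positivity, and $S_tj^*=j^*S_t^0$, where $S^0_t$ is the heat semigroup of the sphere. For $\phi\geq0$ we have $\phi\leq j^*j_*\phi$, whence
\[
S_1\phi\leq j^*S_1^0j_*\phi\ll\textstyle\int\phi\,dm .
\]
So $S_{1/2}$ has norm $O(1)$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. It follows that the kernel of $S_t-\Pi$ is $O(e^{-ct})$ for $t\geq1$. It is also at least $-1/V$ for all $t$. Splitting the integral at $t=1+c^{-1}\log V$ gives $g_v\geq-O((\log N)/N)$.

Now let $v$ lie over a prime $\ell$. Put $n=\operatorname{lcm}(15,MP)$, and let $X'=X(n)$, of degree $V'$ over the $j$-line. A value of $g_v$ is a sum of $V'/V$ values of the analogous function $g'_v$ on $X'$. Hence it suffices to show that $g'_v\geq0$ if $\ell\nmid n$, and that $g'_v\geq-8(\log\ell)/V'$ if $\ell\mid n$.

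The normalisation of the $j$-line over $\Z[\zeta_n]$ in $X'$ is regular, and smooth away from $n$. For $\ell\mid n$ its fibre $\mathcal F$ is reduced and has $\ell+1$ components, permuted doubly transitively by $\SL_2(\F_\ell)$. Each component passes through each of the $V'/(12\ell(\ell+1))$ supersingular points \cite[Chapters 10, 12, 13]{km}.

The measure $\mu'_v$ is uniform on the points $\xi_\Gamma$ attached to the components $\Gamma$ of the fibre. By the minimum principle and the symmetry of $g'_v$, it is enough to bound $g_v'(\xi_\Gamma,\cdot)$ from below. This function vanishes if $\ell\nmid n$. If $\ell\mid n$, let $s\geq V'/(12\ell(\ell+1))$ be the intersection number of two distinct components. Then $\Gamma^2=-\ell s$, so $g_v'(\xi_\Gamma,\cdot)$ is the model function of the vertical divisor
\[
\frac1{(\ell+1)s}\Big(\Gamma-\frac{\mathcal F}{\ell+1}\Big).
\]
The model function of $\mathcal F$ is the constant $(\log\ell)/(\ell-1)$. The minimum is therefore at least $-12\ell(\log\ell)/((\ell^2-1)V')\geq-8(\log\ell)/V'$.
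\end{proof}

We shall also need the local form of $j$ near its branch points.

\begin{lem}\label{discs}
Put $\delta_v=1/2000$ for infinite $v$ and $\delta_v=|6N|_v^{C}$ for finite $v$, where $C$ is a large absolute constant. Let $U$ be one of the three disjoint discs $|1/j|_v<\delta_v$, $|j|_v<\delta_v$, $|j-1728|_v<\delta_v$. Then $U$ and any component of $j^{-1}(U)$ can be identified with the open unit disc in such a way that $j$ becomes $t\mapsto t^e$, with the branch point at the origin.
\end{lem}

\begin{proof}
For infinite $v$ this is the classification of the finite coverings of a punctured disc. For finite $v$ and the disc around $\infty$, it follows from the theory of the Tate curve.

For the other two discs, use the families $y^2=x^3+ux+1$ and $y^2=x^3+x+u$. Their $j$-invariants are M\"obius functions of $u^3$ and $u^2$ respectively. Make a change of coordinates giving the fibre $u=0$ good reduction, and put $u=6^{C_0}u'$ with $C_0$ a large absolute constant. We obtain an elliptic curve over $\mathcal O_{\C_v}[[u']]$.

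By smoothness, an $N$-torsion point of the fibre $u'=0$ extends to a section $T$. Then $[N]T$ lies in the formal group, with parameter divisible by $u'$. The series $[N](t)=Nt+\cdots$ has an inverse on $|t|_v<|N|_v^2$. So $T$ can be corrected to an analytic $N$-torsion section over $|u'|_v<|N|_v^2$. Thus $j$ splits over a Kummer covering of $U$ of degree $3$ or $2$, and each component of $j^{-1}(U)$ is a quotient of that covering.
\end{proof}

\subsection{Two-sided bounds}

The next lemma is the basic observation. It rests on the minus sign in \eqref{voronoi}.

\begin{lem}\label{twosided}
Let $H\geq\log N$. Let $x$ be a non-CM point and $z$ a non-cuspidal point, both of height at most $2H$. Put $\Lambda=\|z\|^2$ if $z$ is non-CM, and $\Lambda=0$ otherwise. Put $A^\pm(y)=\max\{0,\pm\langle y,z\rangle\}$. Then for $B\geq1$, $u=B/N$ and either sign,
\[
\sum_yA^\pm(y)\,\theta\Big(\frac{\nu(x,y)}B\Big)\leq\Lambda\,\theta\Big(\frac{\nu(x,z)}B\Big)+O\big((H+\Lambda)(1+Bu^{1/2}+Bu^2)\big).
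\]
\end{lem}

\begin{proof}
Denote the left side by $\Sigma^\pm(x,B)$. If $y\neq z$ occurs in $Z_nx$, then $A^+(y)\ll(H+\log n)/N$ by \eqref{isog} and \eqref{mumford}. Also $\log n\leq H+n/N$. Using \eqref{coef} and $\deg Z_n\leq4\sigma(n)$, we get for every $B>0$
\begin{equation}\label{plus}
\Sigma^+(x,B)\leq\Lambda\,\theta(\nu(x,z)/B)+O\big(HB(u+u^2)\big).
\end{equation}
This proves one case. It also holds with $wx$ in place of $x$, since $h(wx)\ll H$. Now \eqref{voronoi} with $c=1$ gives
\[
\Sigma^-(x,B)=\Sigma^+(x,B)+\frac B{B_1}\big(\Sigma^+(wx,B_1)-\Sigma^-(wx,B_1)\big),\qquad B_1=\frac N{4\pi^2B}.
\]
Discard the last term, and apply \eqref{plus} and \eqref{theta}. Since $B_1\leq N$, the second summand is at most $O(\Lambda B/\sqrt{B_1}+HBB_1/N)=O(\Lambda Bu^{1/2}+H)$.
\end{proof}

\begin{prop}\label{norm}
If $x$ is a non-CM point, and both $N$ and $h(x)/\log N$ exceed an absolute constant, then $\|x\|^2\geq h(x)/7$.
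\end{prop}

\begin{proof}
Write $j=j(x)$ and $h=h(x)$. Let $\mathcal R$ consist of the other $V-1$ points above $j$, the cusps, and the elliptic points. We claim that
\begin{equation}\label{local}
\sum_{y\in\mathcal R}g_v(x,y)\geq\log^+|j|_v+\tfrac23\log^+|j|_v^{-1}+\tfrac12\log^+|j-1728|_v^{-1}-\gamma_v,
\end{equation}
where $\sum_vn_v\gamma_v\ll\log N$. Each term on the left is at least $-\epsilon_v$. Each of the three terms on the right is $O(\log\delta_v^{-1})$ unless $j$ lies in the corresponding disc of Lemma~\ref{discs}. So we may suppose that $j$ lies in one of these discs.

Let $t$ be the coordinate of $x$ in its component and $e$ the degree of that component. By the minimum principle, on this component $g_v$ is at least the Green function of the unit disc minus $\epsilon_v$. At infinite places there is a further error $O(1/V)$, because we must first subtract $\frac1{2V}\log(1+|j|^{\pm2})$ to make $g_v(x,\cdot)$ superharmonic.

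The Green function of the disc is $-\log|t-t'|_v$ for finite $v$, and $\log|1-t\bar t'|-\log|t-t'|$ for infinite $v$. Hence the points $\zeta t$ with $\zeta^e=1\neq\zeta$, which belong to $\mathcal R$, contribute at least $(e-1)\log|t|_v^{-1}$, less $\log e$ if $v$ is infinite. If the centre is a cusp or an elliptic point, it also belongs to $\mathcal R$ and contributes $\log|t|_v^{-1}$. In the remaining cases $e=3$ over $0$ and $e=2$ over $1728$. Finally, $e\log|t|_v^{-1}$ differs from the relevant $\log^+$ by $\log\delta_v^{-1}$. This proves \eqref{local}.

Sum \eqref{local} over $v$ and use \eqref{hodge}. We obtain
\[
\sum_{y\in\mathcal R}\langle x,y\rangle\leq2h-\tfrac{13}6h+O(hN^{-1/2}+\log N).
\]
The whole fibre above $j$ has class zero, and so does each cusp. So the left side is $-\|x\|^2$ plus the terms from the elliptic points. For an elliptic point $z$, apply Lemma~\ref{twosided} with $B=N^{1/3}$ and keep only the term $y=x$. This gives $\langle x,z\rangle\geq-O(hN^{-1/6})$. Hence $\|x\|^2\geq h/6-O(hN^{-1/6}+\log N)$.
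\end{proof}

Call a non-CM point an \emph{$H$-point} if its height lies in $[H/2,2H]$.

\begin{corol}\label{bounds}
Suppose that $N$ and $H/\log N$ exceed an absolute constant, and let $x,z$ be $H$-points.
\begin{enumerate}
\item[(a)] For $B\geq1$ and $u=B/N$,
\[
\sum_{n\leq B}|\langle Z_nx,z\rangle|\ll\sum_y|\langle y,z\rangle|\,\theta\Big(\frac{\nu(x,y)}B\Big)\ll\|z\|^2\big(B^{1/2}+Bu^{1/2}+Bu^2\big).
\]
\item[(b)] For every finite set $\mathcal Y$ of $H$-points not containing $z$,
\[
\sum_{y\in\mathcal Y}|\langle y,z\rangle|\,\nu(x,y)^{-1/2}\leq\|z\|^2\big(\nu(x,z)^{-1/2}+O(|\mathcal Y|N^{-1/6})\big).
\]
\end{enumerate}
\end{corol}

\begin{proof}
By Proposition~\ref{norm} we have $H\ll\|z\|^2$, so (a) follows from Lemma~\ref{twosided}. For (b), take $B=N^{1/3}$ in that lemma. With $y$ in place of $x$, it gives $A^-(y)\ll\|z\|^2$ for $y\in\mathcal Y$. Now apply it to $x$, keep only the terms in $\mathcal Y$, insert the first pair of inequalities in \eqref{theta}, and divide by $\frac12\sqrt{\pi B}$. This proves (b) with $A^-(y)$ in place of $|\langle y,z\rangle|$. By \eqref{mumford} the two differ by $O(\|z\|^2/N)$.
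\end{proof}

\subsection{A non-vanishing statement}

Let $\lambda$ be a real multiplicative function whose Euler factors have the form
\[
\sum_k\lambda(\ell^k)t^k=(1-\alpha_\ell t)^{-1}(1-\beta_\ell t)^{-1},\qquad|\alpha_\ell|,|\beta_\ell|\leq1.
\]
Thus $|\lambda(n)|\leq\tau(n)$. For a real divisor $D$ supported on non-CM points, put
\[
\kappa(y)=\sum_{n\geq1}\frac{\lambda(n)}n\coef_y(Z_nD),\qquad\kappa_N(y)=\sum_{n\mid N^\infty}\frac{\lambda(n)}n\coef_y(Z_nD).
\]
Both sums converge absolutely, by \eqref{coef}.

\begin{prop}\label{key}
For every $s\geq1$ there are $\varepsilon>0$ and $B_0$, and for every $B\geq B_0$ there is a constant $c$, all effectively computable, with the following property. Let $N\geq c$ and $H\geq c\log N$. Let $D$ have coefficients in $[-1,1]$, and let its support consist of at most $s$ non-CM points $x$, each with $|h(x)-H|\leq H/4$. If $|\kappa_N(z_0)|\geq1/4$ for some point $z_0$, then there is an $H$-point $z$ such that
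\[
\Big|\sum_{n\leq B}\frac{\lambda(n)}n\langle Z_nD,z\rangle\Big|\geq\varepsilon\|z\|^2 .
\]
\end{prop}

It is important that $\varepsilon$ does not depend on $B$.

\begin{proof}
Let $\Sigma$ be the support of $D$.

\emph{Step 1: $\kappa$ is not small everywhere.} For $\ell\nmid N$, Rankin's identity says that the inverse of $\sum_k\lambda(\ell^k)T_{\ell^k}\ell^{-k}$ is
\[
R_\ell=\Big(1-\frac{\alpha_\ell\beta_\ell}\ell\Big)^{-1}\Big(1-\frac{\alpha_\ell T_\ell}\ell+\frac{\alpha_\ell^2}\ell\Big)\Big(1-\frac{\beta_\ell T_\ell}\ell+\frac{\beta_\ell^2}\ell\Big).
\]
This operator has norm at most $18$ on bounded functions of a non-CM point. Applied to $\kappa$, it removes the terms with $\ell\mid n$.

Fix $k_0$ with $\sum_{k>k_0}\tau(k^2)k^{-2}\leq1/2$. Let $\mathcal P$ be the set of primes $\ell\leq k_0$ not dividing $N$. For each $x\in\Sigma$ such that $\nu(x,z_0)$ is finite and has a prime factor not dividing $N$, add one such factor to $\mathcal P$. By \eqref{coef},
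\[
\Big(\prod_{\ell\in\mathcal P}R_\ell\Big)\kappa\,(z_0)=\kappa_N(z_0)\sum_k\frac{\lambda(k^2)}{k^2},
\]
where $k$ runs over the integers prime to $N$ and to $\mathcal P$. The last sum is at least $1/2$. Hence $|\kappa(y_0)|\geq2\delta$ for some $y_0$, where $\delta=18^{-k_0-s}/16$.

\emph{Step 2: truncation.} Write $b=\sum_{n\leq B}\lambda(n)n^{-1}Z_nD=\sum_yb(y)\,y$. Since $\tau(n)\ll n^{1/4}$, there is an absolute constant $C_1\geq1$ with
\[
|b(y)|\leq C_1\sum_{x\in\Sigma}\nu(x,y)^{-3/4},\qquad\text{and}\qquad b(y)-\kappa(y)\ll sB^{-1/4}.
\]
So $|b(y_0)|\geq\delta$ once $B\geq B_0(s)$.

\emph{Step 3: a maximum principle.} Define $B_*$ by $C_1B_*^{-1/4}=\delta/(2s+2)$. Let $S$ be the set of points $y$ with $\nu(x,y)\leq B_*$ for some $x\in\Sigma$. Then $|S|$ is bounded in terms of $s$. If $c$ is large, \eqref{isog} shows that $S$ and the support of $b$ consist of $H$-points. Put $m_x=1$ for $x\in\Sigma$ and $m_x=1/|S|$ for $x\in S\setminus\Sigma$, and let
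\[
\psi(y)=\sum_{x\in S}m_x\,\nu(x,y)^{-1/2}\leq s+1 .
\]
Let $R$ be the maximum of $|b|/\psi$ on the support of $b$. Then $\delta/(s+1)\leq R\leq C_1$. Outside $S$ we have $|b|\leq C_1B_*^{-1/4}\psi\leq R\psi/2$. So the maximum is attained at some $z\in S$, and $|b(z)|\geq R/|S|$.

We now make this maximum strict. Put
\[
\psi'=\psi-\tfrac14m_z\,\nu(z,\cdot)^{-1/2}\geq\tfrac34\psi,\qquad R'=|b(z)|/\psi'(z).
\]
Then $R\leq R'\leq2C_1$, and $|b|\leq\frac23R'\psi'$ outside $S$. Let $y\in S$ with $y\neq z$, and put $\nu=\nu(z,y)\geq2$. If $\nu$ is finite, the inequality $\nu(x,y)\leq\nu(x,z)\nu$ gives
\[
\nu^{1/2}\psi(y)\geq\psi(z)+m_y(\nu^{1/2}-\nu^{-1/2})\geq\psi(z)+\frac1{2|S|}.
\]
Hence, whether or not $\nu$ is finite,
\[
\frac{\psi'(y)}{\psi(y)}\geq1-\frac{m_z}{4\psi(z)+2/|S|}\geq\frac{\psi'(z)}{\psi(z)}+\varepsilon_1,
\]
where $\varepsilon_1\in(0,1/3]$ depends only on $s$. It follows that $|b(y)|\leq(1-\varepsilon_1)R'\psi'(y)$ for all $y\neq z$.

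The function $\psi'$ is a combination of the functions $\nu(x,\cdot)^{-1/2}$ with non-negative coefficients of sum at most $s+1$. The support of $b$ has $O(sB^2)$ points. So Corollary~\ref{bounds}(b) yields
\[
\sum_{y\neq z}|b(y)\langle y,z\rangle|\leq\|z\|^2\big((1-\varepsilon_1)|b(z)|+O(s^2B^2N^{-1/6})\big).
\]
Therefore $|\langle b,z\rangle|\geq\|z\|^2\big(\varepsilon_1|b(z)|-O(s^2B^2N^{-1/6})\big)$. As $|b(z)|$ is bounded below in terms of $s$, the proposition follows.
\end{proof}

\section{The case of arbitrary number fields}\label{general}

In this section $\lambda(n)=1$ for all $n$. We use the theorem of Kolyvagin and Logachev, which also follows from the work of Kato: if $f$ is a newform of weight $2$ on $\Gamma_0(N_f)$ and $L(f,1)\neq0$, then $A_f(\Q)$ is finite \cite{kl}, \cite[Corollary 14.3]{kato}.

\begin{prop}\label{winding}
For every $s$ there is an effectively computable $c(s)$ with the following property. Let $D$ be a $G_\Q$-invariant sum of at most $s$ distinct non-CM points of height $H$. Suppose that $N\geq c(s)$ and $H\geq c(s)\log N$. Then every non-CM point $z_0$ satisfies
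\begin{equation}\label{small}
\Big|\sum_{x\,:\,\nu(x,z_0)\mid N^\infty}\frac{\coef_x(D-wD)}{\nu(x,z_0)}\Big|<\frac14 .
\end{equation}
\end{prop}

\begin{proof}
The component of $D$ in $\J_f$ vanishes unless $L(f,1)=0$. By Lemma~\ref{modular}, $L(\Phi_{D,z},1)=0$ for every $z$. Splitting the Mellin integral at $i/\sqrt N$, we get
\begin{equation}\label{relation}
\sum_{n\geq1}\frac{e^{-2\pi n/\sqrt N}}n\langle Z_n(D-wD),z\rangle=0 .
\end{equation}
Let $z$ be an $H$-point, and apply Corollary~\ref{bounds}(a) on dyadic intervals. The terms of \eqref{relation} with $n>B$ contribute $O(s\|z\|^2(B^{-1/2}+N^{-1/4}))$. For $B\leq N^{1/4}$, replacing the exponential by $1$ in the other terms costs no more than this. Hence
\[
\sum_{n\leq B}\frac1n\langle Z_n(D-wD),z\rangle\ll s\|z\|^2(B^{-1/2}+N^{-1/4}).
\]
For the divisor $D-wD$, the number $\kappa_N(z_0)$ is the sum in \eqref{small} multiplied by $\prod_{\ell\mid N}(1-\ell^{-2})^{-1}\geq1$. By \eqref{isog}, the points of $wD$ have height $H+O(\log N)$. If \eqref{small} failed, we would therefore contradict Proposition~\ref{key} by taking first $B$ and then $c(s)$ large in terms of $s$.
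\end{proof}

\subsection{The Borel case}

\begin{corol}\label{borel}
For every $d$ there is an effectively computable $c'(d)$ such that the following statements hold for all primes $p>c'(d)$.
\begin{enumerate}
\item[(a)] If $x\in X_0(p)$ is a non-CM point of degree at most $2d$, then $wx$ is a Galois conjugate of $x$.
\item[(b)] Let $E$ be a non-CM elliptic curve over a field of degree at most $d$. The image of $\bar\rho_{E,p}$ does not lie in the normaliser of a split Cartan subgroup. If it does not contain $\SL_2(\F_p)$, it lies in a Borel subgroup or in the normaliser of a non-split Cartan subgroup.
\end{enumerate}
\end{corol}

\begin{proof}
(a) By Theorem~\ref{mw}, the height $h(x)$ is at least a fixed power of $p$. So Proposition~\ref{winding} applies to the Galois orbit $D$ of $x$. If $wx$ were not in this orbit, the sum in \eqref{small} with $z_0=x$ would be $1+O(d/p)$.

(b) Suppose that the image preserves a pair of lines. By (a), each conjugate of $j(E)$ is then joined by $p$-isogenies to two other conjugates. But the graph of $p$-isogenies between non-CM curves is a union of trees, so it has no finite non-empty subgraph of minimal valency at least $2$. The last assertion follows from the classification of the subgroups of $\GL_2(\F_p)$ \cite[\S2]{serre}, since the projective images $A_4$, $S_4$, $A_5$ do not occur for $p>60d+1$ (an argument of Serre; see \cite[\S1.1]{lefourn}).
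\end{proof}

\subsection{The normaliser of a split Cartan case}

\begin{proof}[Proof of Theorem~\ref{splitmain}]
Corollary~\ref{borel}(b) gives $q\leq c'(d)$. Let $p$ be large in terms of $d$, and suppose that the image of $\bar\rho_{E,p}$ does not contain $\SL_2(\F_p)$. There are two cases. In the Borel case, let $X'=X_0(p)$ and let $S\subset X'(\bar\Q)$ be the Galois orbit of a $K$-point $(E,C)$. In the non-split case, $G_K$ preserves a pair $\{\pm\iota\}$. We then let $X'=X_{\rm ns}(p)$ and let $S$ consist of the conjugates of $(E,\pm\iota)$. In both cases $|S|\leq2d$, and $S$ is stable under $G_\Q$ and under $w_p$. In the first case the last assertion is Corollary~\ref{borel}(a).

Let $X=X_0(q)\times_{X(1)}X'$. Isogenies of degree $q$ make the non-CM points of $X'$ into a union of $(q+1)$-regular trees. The non-CM points of $X$ are the oriented edges, and $w_q$ reverses the orientation. Write $o(e)$ and $t(e)$ for the origin and the end of an edge $e$.

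A morphism between two edges is a pair of isogenies of the same degree, one between the origins and one between the ends, which form a commutative square with the edges. Hence $\nu(e,e')$ is a power of $q$ exactly when $e$ and $e'$ lie in the same tree, and in that case
\begin{equation}\label{edges}
\nu(e,e')=q^{\max\{\dist(o(e),o(e')),\ \dist(t(e),t(e'))\}}.
\end{equation}

Because $K=\Q(j(E))$, the $G_K$-stable pair of lines of $E[q]$ determines exactly two edges leaving each point of $S$. Let $D$ be the sum of all these edges. It is $G_\Q$-invariant and has at most $4d$ terms. By Theorem~\ref{mw}, Proposition~\ref{winding} applies to it. Every edge of $wD$ ends at a point of $S$.

Choose $v\in S$ such that the other points of $S$ in its tree, if there are any, all lie in a single branch at $v$. Call an edge leaving $v$ \emph{free} if its branch contains no other point of $S$. If $q$ is odd, at least $q\geq3$ of the $q+1$ edges are free. If $q=2$, our extra hypothesis makes all three of them free. In either case there are free edges $e_1$ and $e_2$ such that $e_1$ occurs in $D$ and $e_2$ does not.

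No edge $e\neq e_1$ of $D$ or $wD$ ends beyond $v$ in the branch of $e_1$ or of $e_2$. So \eqref{edges} gives $\nu(e,e_1)=\nu(e,e_2)$ for every such edge in this tree. On the other hand, $\nu(e_1,e_1)=1$ and $\nu(e_1,e_2)=q^2$, and $e_1$ does not occur in $wD$. The edges of other trees contribute $O(d/p)$ to \eqref{small}, because for them $\nu$ must be divisible by $p$. So the sums in \eqref{small} for $z_0=e_1$ and $z_0=e_2$ differ by $1-q^{-2}+O(d/p)>1/2$. This contradicts Proposition~\ref{winding}.
\end{proof}

\begin{rem}
With a constant depending also on $q$, the proof works whenever $G_K$ preserves a set of $k$ lines of $E[q]$ with $2\leq k\leq q-1$. Note also that Theorem~\ref{splitmain} applies to the quadratic $\Q$-curves of \cite[Theorem 1.7]{lemos2}, including the degrees $2,3,5,7,13$ excluded there. Apart from the question of the determinant, it replaces the constant of that theorem by an absolute one.
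\end{rem}

\section{The case of quartic fields}\label{quartic}

Fix an admissible quartic field $F$. From now on, implied constants may depend on $F$. Let $\eta$ be the quadratic character of $F/F_0$. Let $\varrho$ be the representation of $G_\Q$ induced from $\eta$, let $m$ be its conductor, and write $L(\varrho,s)=\sum_n\lambda(n)n^{-s}$.

The image of $\varrho$ is dihedral of order $8$. So $\det\varrho\neq1$, and for $\ell\nmid m$ we have $|\lambda(\ell)|=2$ if the Frobenius at $\ell$ is central and $\lambda(\ell)=0$ otherwise. By Chebotarev's theorem,
\begin{equation}\label{cheb}
\prod_{\ell\leq U}E_\ell\ll(\log U)^{-1/2},\qquad\text{where }E_\ell=\Big(1-\frac1\ell\Big)\sum_{k\geq0}\frac{|\lambda(\ell^k)|}{\ell^k}\geq\frac12 .
\end{equation}
We take $X=X_{\rm ns}(p)$ and $N=p^2$, with $p\nmid m$.

\subsection{A sieve estimate}

\begin{prop}\label{sieve}
Let $N$ and $H/\log N$ be large, and let $x,z$ be $H$-points. If $N^{9/10}\leq Y\leq N^{11/10}$ and $u=Y/N$, then
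\[
\sum_{n\leq Y}|\lambda(n)\langle Z_nx,z\rangle|\ll\|z\|^2\,\frac{Y(u^{1/2}+u)}{(\log N)^{1/4}}.
\]
\end{prop}

Put $\mathcal M=Y(u^{1/2}+u)$ and $a(n)=\langle Z_nx,z\rangle/\|z\|^2$. By \eqref{mumford} and Proposition~\ref{norm}, there is an absolute constant $C$ such that $a(n)\leq C\sigma(n)/N+\coef_z(Z_nx)$ for $n\leq N^2$. For these $n$ define
\[
G(n)=\Big(\frac{2C\sigma(n)}N+2\coef_z(Z_nx)-a(n)\Big)e^{-n/Y}\geq|a(n)|e^{-n/Y},
\]
and put $G(n)=0$ for $n>N^2$. We shall sieve this non-negative sequence. Its distribution is governed by the sums $\widehat G(c)=\sum_nG(n)r_c(n)$, since
\begin{equation}\label{multiples}
G_e:=\sum_{e\mid n}G(n)=\frac1e\sum_{c\mid e}\widehat G(c).
\end{equation}

\begin{lem}\label{ramanujan}
For $c\leq N^{1/10}$ we have $\widehat G(c)\ll\tau(c)\mathcal M$. Moreover,
\[
\sum_{c\leq N^{1/10}}\frac{\tau(c)^4}c\,|\widehat G(c)|\ll\mathcal M(\log\log N)^{O(1)}.
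\]
\end{lem}

\begin{proof}
By Corollary~\ref{bounds}(a), removing the cut-off at $N^2$ changes $\widehat G(c)$ by $O(1)$. We treat the three parts of $G$ in turn.

For $k$ prime to $c$, the sum $\sum_{a\leq t/b}ae^{2\pi ikab/c}$ is $O(t^2/b^2)$ if $c\mid b$, and $O(ct/b)$ otherwise. Hence $\sum_{n\leq t}\sigma(n)r_c(n)\ll t^2/c+c^2t\log2t$. So the first part contributes $O(\mathcal M/c)$. By \eqref{coef}, the second part contributes $O(c\sqrt Y)$, which is also $O(\mathcal M/c)$.

For the third part we use \eqref{voronoi}, as we may because $c<p$. Put $Y_c=Nc^2/(4\pi^2Y)\leq N^{1/3}/2$ and $\nu_y=\nu(wx,y)$. Since $|r_c(n)|\leq\sum_{e\mid(c,n)}e$, the contribution is at most
\[
\frac Y{Y_c}\sum_y\frac{|\langle y,z\rangle|}{\|z\|^2}\sum_{e\mid c}e\sum_{k\,:\,e\mid\nu_yk^2}\exp(-\nu_yk^2/Y_c).
\]
The $k$ in the last sum are the multiples of an integer $k_e$ with $k_e^2\geq e/(e,\nu_y)$. So that sum is $\theta(\nu_yk_e^2/Y_c)$. Apply \eqref{theta}, and note that $Y/\sqrt{Y_c}\ll\mathcal M/c$. Altogether,
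\begin{equation}\label{Ghat}
\widehat G(c)\ll\frac{\mathcal M}c+\mathcal M\,\tau(c)\sum_ym_y\sqrt{\frac{(c,\nu_y)}c},\qquad m_y=\frac{|\langle y,z\rangle|}{\|z\|^2}\,\frac{\exp(-\nu_yN^{-1/3})}{\sqrt{\nu_y}}.
\end{equation}
Corollary~\ref{bounds}(a) for $wx$ with $B=2N^{1/3}$, together with \eqref{theta}, gives
\begin{equation}\label{mass}
\sum_ym_y\exp(\tfrac12\nu_yN^{-1/3})\ll1 .
\end{equation}
The first assertion follows. For the second, combine \eqref{Ghat} and \eqref{mass} with
\[
\sum_{c\geq1}\frac{\tau(c)^5(c,\nu)^{1/2}}{c^{3/2}}\ll\prod_{\ell\mid\nu}\big(1+O(1/\ell)\big)\ll(\log\log20\nu)^{O(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sieve}]
Put $t=\frac1{100}\log\log N$, $U=N^{1/t}$ and $\Delta=N^{1/20}$. We may assume that $U\leq\Delta$. Call an integer \emph{smooth} if all its prime factors are at most $U$, and let $n_U$ be the largest smooth divisor of $n$.

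We first apply Rankin's trick with exponent $A_1/\log U$, where $A_1$ is a large constant. It bounds the sum of $\tau(e)^3/e$ over the smooth $e>\Delta$ by $O_{A_1}((\log N)^8\exp(-A_1t/20))$. Hence
\begin{equation}\label{rankin}
\sum_{e>\Delta,\ e\text{ smooth}}\frac{\tau(e)^3}e\ll_A(\log N)^{-A}\qquad\text{for every }A>0 .
\end{equation}

An integer $n\leq N^2$ has at most $2t$ prime factors larger than $U$, counted with multiplicity. So $|\lambda(n)|\leq4^t|\lambda(n_U)|$. Write $|\lambda(n_U)|=\sum_{e\mid n}\gamma(e)$. Then $\gamma$ is multiplicative, is supported on smooth integers, and satisfies $|\gamma|\leq\tau$. Therefore
\[
\sum_nG(n)|\lambda(n_U)|\leq\sum_{e\leq\Delta}\gamma(e)G_e+\sum_{n\,:\,n_U>\Delta}G(n)\tau(n)^2 .
\]

We bound the last sum by Cauchy's inequality. By \eqref{multiples} and Lemma~\ref{ramanujan}, we have $G_e\ll\mathcal M\tau(e)^2/e$ for $e\leq N^{1/10}$. If $n_U>\Delta$, then $n$ has a smooth divisor in $(\Delta,\Delta^2]$. So \eqref{rankin} gives $\sum_{n_U>\Delta}G(n)\ll_A\mathcal M(\log N)^{-A}$. On the other hand, Landreau's inequality \cite{landreau},
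\[
\tau(n)^4\ll\sum_{e\mid n,\ e\leq n^{1/20}}\tau(e)^{O(1)},
\]
gives $\sum_nG(n)\tau(n)^4\ll\mathcal M(\log N)^{O(1)}$. Hence the last sum is $O(\mathcal M/\log N)$.

In the main term, insert \eqref{multiples} and remove the condition $e\leq\Delta$ by means of \eqref{rankin}. This gives
\[
\sum_{e\leq\Delta}\gamma(e)G_e=\sum_{c\leq\Delta}\widehat G(c)\sum_{e\,:\,c\mid e}\frac{\gamma(e)}e+O\Big(\frac{\mathcal M}{\log N}\Big).
\]
The inner sum is an Euler product. Its factor at a prime $\ell\leq U$ not dividing $c$ is $E_\ell$. Its factor at $\ell^k\,\|\,c$ has absolute value at most $4(k+1)\ell^{-k}$. By \eqref{cheb}, the inner sum is $O(\tau(c)^4c^{-1}(\log U)^{-1/2})$. Lemma~\ref{ramanujan} now yields
\[
\sum_nG(n)|\lambda(n)|\ll4^t\mathcal M\,\frac{(\log\log N)^{O(1)}}{(\log N)^{1/2}}\ll\frac{\mathcal M}{(\log N)^{1/4}}.\qedhere
\]
\end{proof}

\subsection{The normaliser of a non-split Cartan case}

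The theorem of Kolyvagin and Logachev is now replaced by the following result.

\begin{thm}[{Nekov\'a\v r \cite[Theorem B]{nekovar}}]\label{nek}
Let $\mathbf g$ be a cuspidal Hilbert newform of parallel weight $2$ and trivial character over a totally real field $k$. Let $\mathcal V$ be its self-dual $\mathfrak r$-adic representation, for a prime $\mathfrak r$ of its coefficient field. Suppose that some element of $G_k$ acts on $\mathcal V$ with eigenvalues $1$ and $\mu$, where $\mu$ is not a root of unity. If $L(\mathbf g,1)\neq0$, then $H^1_f(k,\mathcal V)=0$.
\end{thm}

\begin{lem}\label{twisted}
There is a real function $W$ on $(0,\infty)$, depending only on $F$ and $p$, with
\[
W(t)=W_0+O(t^{1/4}),\qquad W_0\asymp1,\qquad W(t)\ll(1+t)^{-4}
\]
uniformly in $p$, and with the following property. If $G_{F_0}$ acts on $D\in\J$ through $\eta$, then
\[
\sum_{n\geq1}\frac{\lambda(n)}n\,W\Big(\frac nN\Big)\langle Z_nD,z\rangle=0\qquad\text{for all }z\in\J.
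\]
\end{lem}

\begin{proof}
Let $f$ be a newform of level $N=p^2$, and let $\mathbf g$ be the twist by $\eta$ of its base change to $F_0$. This form is cuspidal, because $F_0$ is real, and it has trivial character.

We first check the hypothesis of Theorem~\ref{nek}. Choose a prime $r\geq5$ with $r\nmid pm$ and $a_r(f)\neq0$, unramified in the coefficient field of $f$. All conjugates of $a_r(f)$ have absolute value less than $r$. So $a_r(f)$ is a unit at some prime $\mathfrak r\mid r$, and $f$ is ordinary there. Inertia at $r$ then acts on $\mathcal V$ through the trivial and the cyclotomic characters, and it supplies the required element.

Suppose that the component $D_f$ of $D$ in $\J_f$ is non-zero. Then the $\eta$-part of $A_f(F)\otimes\Q$ is a non-zero vector space over the coefficient field. By Kummer theory $H^1_f(F_0,\mathcal V)\neq0$, and hence $L(\mathbf g,1)=0$. Thus $L(\mathbf g,1)D_f=0$ for every $f$.

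Let $\chi$ be the non-principal Dirichlet character modulo $pm$ induced by $\det\varrho$. Rankin's identity gives
\[
L(\mathbf g,s)=L(\chi,2s-1)\sum_na_n(f)\lambda(n)n^{-s}.
\]
The function $(Nm/4\pi^2)^s\Gamma(s)^2L(\mathbf g,s)$ is entire and satisfies a functional equation under $s\mapsto2-s$. We claim that its sign is $+1$. Indeed, the base change of $f$ has sign $\chi_0(-p^2)=1$, where $\chi_0$ is the character of $F_0$. Twisting by $\eta$, whose conductor is prime to $p$, multiplies the sign by $\eta(p^2\mathcal O_{F_0})\prod_{v\mid\infty}\eta_v(-1)$. This factor is $1$, because $F$ is totally real or totally imaginary.

The approximate functional equation \cite[Theorem 5.3]{ik} therefore reads
\[
L(\mathbf g,1)=2\sum_n\frac{a_n(f)\lambda(n)}nW\Big(\frac nN\Big),\qquad W(t)=\frac1{2\pi i}\int_{(2)}\Gamma(1+s)^2L(\chi,1+2s)\Big(\frac{4\pi^2t}m\Big)^{-s}\frac{ds}s .
\]
The function $W$ does not depend on $f$, and it depends on $p$ only through one Euler factor. Moving the contour to $\operatorname{Re}s=-1/4$ and to $\operatorname{Re}s=4$ gives the stated bounds, with $W_0=L(\chi,1)$. Finally, $\langle Z_nD_f,z\rangle=a_n(f)\langle D_f,z\rangle$ by Lemma~\ref{modular}. Summing over $f$ proves the lemma.
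\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
By Corollary~\ref{borel}, it suffices to show that for large $p$ the image of $\bar\rho_{E,p}$ does not lie in the normaliser of a non-split Cartan subgroup. Suppose that it does. Then there is a point $x\in X_{\rm ns}(p)$ above $j(E)$ such that $x+wx$ is defined over $K$. Since $F\subseteq K$, we may put
\[
D=\sum_{\gamma\in G_{F_0}/G_K}\eta(\gamma)\,\gamma(x+wx).
\]
The group $G_{F_0}$ acts on $D$ through $\eta$. Because $K=\Q(j(E))$, the points in this sum are distinct. There are at most $d$ of them, and they all have height $H=h(j(E))$. By Theorem~\ref{mw}, the ratio $H/\log N$ tends to infinity with $p$. Moreover, $\kappa_N(x)=1+O(d/p)$. So Proposition~\ref{key} gives $\varepsilon>0$, depending only on $d$, such that for each fixed $B\geq B_0$ and all large $p$ there is an $H$-point $z$ with
\begin{equation}\label{head}
\Big|\sum_{n\leq B}\frac{\lambda(n)}n\langle Z_nD,z\rangle\Big|\geq\varepsilon\|z\|^2 .
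\end{equation}

We compare this with the relation of Lemma~\ref{twisted}. Split the range $n>B$ into intervals $(Y/2,Y]$, and put $u=Y/N$. By Corollary~\ref{bounds}(a) and the bound $\lambda(n)\ll n^{1/100}$, such an interval contributes
\[
\ll d\|z\|^2\,Y^{1/100}\big(Y^{-1/2}+u^{1/2}+u^2\big)(1+u)^{-4}.
\]
So the intervals with $Y<N^{9/10}$ or $Y>N^{11/10}$ contribute $O(d\|z\|^2(B^{-1/3}+N^{-1/30}))$ in all. For each of the remaining intervals, Proposition~\ref{sieve} gives the bound
\[
\ll d\|z\|^2(u^{1/2}+u)(1+u)^{-4}(\log N)^{-1/4},
\]
and these sum to $O(d\|z\|^2(\log N)^{-1/4})$. Finally, for $B\leq N^{1/10}$, replacing $W(n/N)$ by $W_0$ in the terms with $n\leq B$ costs $O(d\|z\|^2N^{-1/30})$. Hence the left side of \eqref{head} is
\[
\ll d\|z\|^2\big(B^{-1/3}+(\log N)^{-1/4}\big).
\]
This is a contradiction if we take first $B$ and then $p$ large in terms of $F$ and $d$. All the constants involved are effective.
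\end{proof}

\subsection{The Borel case}

It remains to exclude isogenies over $F$ itself. The argument is a variant of Goldfeld's appendix to \cite{mazur78}.

\begin{prop}\label{noisog}
If $p$ is large in terms of $F$, then no elliptic curve over $F$ has an $F$-rational isogeny of degree $p$.
\end{prop}

\begin{proof}
Let $\psi:G_F\to\F_p^\times$ be the character of such an isogeny, and let $\chi_p$ be the cyclotomic character. By \cite[Theorem 1]{lv}, for $p$ large, either $F$ contains the CM field of an elliptic curve or $\psi^{12}=\chi_p^6$. The only quadratic subfield of $F$ is real, so $\psi^{12}=\chi_p^6$. As $\chi_p$ is surjective, this forces $p\equiv3\pmod4$.

Let $\sum_nb_nn^{-s}$ be the Dedekind zeta function of $F(\sqrt{-p})$, and let $\ell\neq p$ be a prime with $b_\ell\neq0$. Then $\ell$ is a square modulo $p$, and $F$ has a prime $\mathfrak l$ of norm $\ell$. Let $\phi$ be a Frobenius element at $\mathfrak l$ and put $\zeta=\psi(\phi)^2/\ell\in\F_p^\times$. This element is a square and satisfies $\zeta^6=1$, so $\zeta^3=1$.

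If the curve has potentially multiplicative reduction at $\mathfrak l$, then $\zeta=\ell^{\pm1}$, and so $\ell^3\equiv1\pmod p$. Otherwise the trace of $\phi$ is an integer $a$ with $|a|\leq2\sqrt\ell$ \cite[Theorem 3]{st}, and
\[
a^2\equiv\ell(\zeta+2+\zeta^{-1})\equiv\ell\text{ or }4\ell\pmod p .
\]
As $\ell$ is not a perfect square, this forces $\ell\geq p/4$. Thus, apart from at most two primes, every prime $\ell$ with $b_\ell\neq0$ is at least $p/4$, and there are $O(t^{3/2}/p)$ of them up to $t$.

Put $T=p^{15/8}$. An integer $n\leq2T$ with $b_n\neq0$ is the product of a squarefull number, of some of the two exceptional primes, and of at most one of the other primes. So there are $O(T^{1/2}+T^{3/2}/p)$ such integers. For a fixed non-zero smooth function $\Omega\geq0$ supported in $[1,2]$, it follows that
\[
\sum_nb_n\Omega(n/T)\ll_\epsilon Tp^{-1/16+\epsilon}.
\]

On the other hand, let $\xi$ be the character of $\Q(\sqrt{-p})$. Our zeta function equals
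\[
\zeta_F(s)L(\xi,s)L(\xi\chi_0,s)L(\varrho\otimes\xi,s).
\]
On the critical line, Burgess's theorem \cite{burgess} bounds each Dirichlet $L$-function by $p^{3/16+\epsilon}$, and convexity bounds the last factor by $p^{1/2+\epsilon}$, up to powers of $1+|s|$. So, if $\mathcal R$ is the residue at $s=1$, Mellin inversion gives
\[
\sum_nb_n\Omega(n/T)=\mathcal R\,T\!\int\Omega+O_\epsilon(T^{1/2}p^{7/8+\epsilon}).
\]
Comparing the two estimates, we find $\mathcal R\ll_\epsilon p^{-1/16+\epsilon}$. But the Brauer--Siegel theorem for fields of fixed degree \cite{brauer} gives $\mathcal R\gg_\epsilon p^{-\epsilon}$. Hence $p$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quarticmain}]
Every proper subfield of $F$ lies in $F_0$, so $\Q(j(E))=F$. By Theorem~\ref{extension} and Proposition~\ref{noisog}, the image of $\bar\rho_{E,p}$ contains $\SL_2(\F_p)$ once $p$ is large in terms of $F$. Such a prime is unramified in $F$, so the determinant is surjective as well.
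\end{proof}

\end{document}
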